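\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{specthm}{Theorem}
\renewcommand{\thespecthm}{\Alph{specthm}}
\newtheorem{speccor}[specthm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\qform}[1]{\langle #1 \rangle}

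\begin{document}

\title[Birational classification in large dimension]{Generically free representations:\\ birational classification in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katsylo conjectured that generically free representations of a linear algebraic group $G$ are classified, up to equivariant birational isomorphism, by their dimension. The conjecture is known to fail in small dimensions. We prove that, for every $G$ in characteristic zero, it holds in all but finitely many dimensions. In prime characteristic we prove the same for irreducible representations of connected reductive groups. Consequently the field of invariants of a large generically free representation is rational as soon as it is stably rational. For example, for $n \le 6$ the moduli space of complex hypersurfaces of degree $d$ in $\PP^n$ is rational for all large $d$.
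\end{abstract}

\maketitle

Let $G$ be a linear algebraic group (smooth, not necessarily connected) over an algebraically closed field $k$. A representation $V$ of $G$ is \emph{generically free} if a generic vector has trivial scheme-theoretic stabilizer. For $G$ simple, the irreducible representations with this property are known in every characteristic, by work of Guralnick--Lawther and Garibaldi--Guralnick that was completed in \cite{GG}. They matter because each one provides a versal $G$-torsor, defined over the field of invariants $k(V)^G$. The next question is how this field and this torsor depend on $V$.

Write $X \sim Y$ if there is a $G$-equivariant birational isomorphism between $X$ and $Y$, and let $G$ act trivially on the affine spaces $\A^r$. For generically free $V$ and $W$, the no-name lemma gives $V \times \A^{\dim W} \sim W \times \A^{\dim V}$. Vinberg \cite[pp.~494--496]{PV} asked for a classification without the extra factors, and Katsylo \cite{Kat92} conjectured that $V \sim W$ whenever $\dim V = \dim W$. We prove the conjecture in large dimension for all groups.

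\begin{specthm} \label{MT}
Let $G$ be a linear algebraic group over an algebraically closed field of characteristic zero, and let $W$ be a generically free representation of $G$. There is a constant $C$ such that every generically free representation $V$ with $\dim V \ge C$ satisfies
\[
V \sim W \times \A^{\dim V - \dim W}.
\]
In particular, two generically free representations of the same dimension $\ge C$ are equivariantly birational.
\end{specthm}

Some bound depending on $G$ is necessary: Reichstein and Youssin \cite[Th.~1.3]{RY} showed that the conjecture fails for $(\Z/5)^r$ in dimension $r$. Katsylo proved it for $\SL_2$, $\PGL_2$, and the symmetric groups on at most four letters. The case of general semisimple groups is listed as open in \cite{RY}, and Popov \cite[Problem 1.1]{Popov} asked whether even $V \sim V^*$ can fail for them. For each semisimple group, Theorem \ref{MT} leaves only finitely many representations in question.

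In prime characteristic we treat the representations studied in \cite{GG}.

\begin{specthm} \label{MT.p}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic $p > 0$, and let $W$ be a generically free representation of $G$. There is a constant $C$ such that every faithful irreducible representation $V$ with $\dim V \ge C$ satisfies $V \sim W \times \A^{\dim V - \dim W}$.
\end{specthm}

Here faithful is meant scheme-theoretically, and $C$ depends on $p$. We make no attempt to estimate $C$ in either theorem.

\subsection*{Rationality}
Write $V/G$ for any variety with function field $k(V)^G$. Taking invariants in the two theorems gives the following.

\begin{speccor} \label{MT.rat}
In the setting of Theorem \ref{MT} or \ref{MT.p}, the variety $V/G$ is birational to $W/G \times \A^{\dim V - \dim W}$. Hence, for $\dim V$ sufficiently large, $V/G$ is rational if and only if it is stably rational.
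\end{speccor}

Stable rationality of $W/G$ depends only on $G$. In characteristic zero it is known for special groups, for $\SO_n$, and for $\PGL_n$ with $n \mid 420$, among others; see \cite{BL} and \cite{Boh}. Rationality is much harder. It is known for $\SL_2$ \cite{BK}, for certain representations of $\SL_2 \times \SL_2$ \cite{Ma}, and for large indecomposable representations of $\SL_n \ltimes k^n$ \cite{BBB1}. For classical groups, \cite{BBB2} bounds the number of variables one must adjoin to obtain a rational field.

The most studied case is the moduli space of hypersurfaces of degree $d$ in $\PP^n$. For $n = 2$ and large $d$ it is rational, by work of Shepherd-Barron \cite{SB}, Katsylo \cite{Kat89}, and B\"ohning--von Bothmer \cite{BB}. The last of these papers raises the problem for general $n$.

\begin{speccor} \label{MT.hyp}
Suppose $\car k = 0$, fix $n \ge 1$, and put $r := \gcd(d, n+1)$. For $d$ sufficiently large, the moduli space of hypersurfaces of degree $d$ in $\PP^n$ is rational in each of the following cases:
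\begin{enumerate}
\item $n \le 6$;
\item $r$ divides $420$ and is prime to $(n+1)/r$, for instance $r = 1$.
\end{enumerate}
\end{speccor}

\subsection*{Large irreducible representations}
The core of the proof is to fiber a large irreducible representation $V$ equivariantly by linear subspaces. We look for a smaller module $V'$ and a submodule $U \subseteq \Hom(V, V')$ with $\dim U = \dim V' + 1$, such that a generic $v \in V$ is killed by exactly one line in $U$. This is the double bundle method of Bogomolov and Katsylo \cite{BK}. The idea of matching the dimensions by selecting constituents of a tensor product was used for ternary forms in \cite{Kat89} and \cite{BBK}.

To apply the method to every large highest weight we need two new facts. First, the dimensions can always be matched exactly. Second, the constituents can be chosen so that nondegeneracy follows from Borel's fixed point theorem, with no computation.

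\smallskip

Section \ref{bundle.sec} collects lemmas on equivariant bundles, and \S\ref{red.sec} contains two reductions that handle reducible representations and unipotent radicals. We match dimensions in \S\ref{sum.sec} and construct the fibration in \S\ref{fib.sec}. Theorem \ref{MT.p}, Theorem \ref{MT}, and Corollary \ref{MT.hyp} are proved in \S\ref{p.sec}, \S\ref{MT.sec}, and \S\ref{hyp.sec}.

\section{Lemmas on equivariant bundles} \label{bundle.sec}

Fix a generically free representation $W \ne 0$ of $G$ and put $m := \dim W$. All $G$-varieties are irreducible, and we freely replace them by dense $G$-stable open subsets. A \emph{vector bundle on $X$} means a $G$-equivariant vector bundle on such an open subset. An \emph{affine bundle} is an equivariant torsor under a vector bundle, called its linear part. A \emph{section} is a $G$-invariant rational section. We identify a bundle with its total space.

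We use the no-name lemma \cite{BK} in the following form.

\begin{lem} \label{noname}
Let $\F$ be a vector or affine bundle of rank $r$ on $X$.
\begin{enumerate}
\item If $X$ is generically free, then $\F$ is isomorphic to the bundle $X \times \A^r$.
\item If $X$ is generically free or $\car k = 0$, then for generic $x \in X$ every $G_x$-fixed point of $\F_x$ lies on a section.
\end{enumerate}
\end{lem}

\begin{proof}
An affine bundle is the preimage of $1$ under a surjection from a vector bundle to $X \times \A^1$, so it suffices to treat vector bundles. If $X$ is generically free, we may assume that $X \to X/G$ is a torsor \cite[Th.~4.7]{BF}. Then $\F$ descends to $X/G$, where it is generically trivial.

If $\car k = 0$, then by Rosenlicht's theorem \cite{Ros} the geometric generic fiber of $X \dashrightarrow X/G$ is a single orbit $Gx$. The invariant sections over this orbit form the space $\F_x^{G_x}$. Taking invariant sections commutes with extension of the field $k(X)^G$, so (2) follows.
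\end{proof}

\begin{defn*}
A $G$-variety $Y$ is \emph{$W$-rational} if $Y \times W \sim \A^{\dim Y} \times W$. A $G$-variety $X$ is \emph{$W$-ruled} if $X \sim Y \times \A^m$ for some $W$-rational $Y$.
\end{defn*}

\begin{lem} \label{cancel}
\begin{enumerate}
\item An affine bundle on a $W$-rational variety is $W$-rational. In particular, every representation is $W$-rational.
\item If $X$ is generically free and $W$-ruled, then $X \sim W \times \A^{\dim X - m}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), pull the bundle back from $Y$ to the generically free variety $Y \times W$ and apply Lemma \ref{noname}. In (2), $Y$ is generically free, so
\[
X \sim Y \times \A^m \sim Y \times W \sim \A^{\dim Y} \times W. \qedhere
\]
\end{proof}

Our task is therefore to show that large representations are $W$-ruled.

\begin{lem} \label{repeat}
Let $B$ be a product of Grassmannians, on which $G$ acts by projective linear maps and permutations of the factors. Let $V$ and $M \ne 0$ be representations such that $V \sim \E \times M^q$ for a vector bundle $\E$ on $B$ and some $q \ge \dim M + m$. Then $V$ is $W$-ruled.
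\end{lem}

\begin{proof}
Put $K := k(W)^G$ and twist $V$ and $B$ by the generic fiber of $W \dashrightarrow W/G$, a $G$-torsor over $K$. The twist of $V$ is an affine space and dominates the twist of $B$. So the latter is a twisted flag variety with a $K$-point, and is therefore $K$-rational \cite[21.20]{Borel}. Its function field is $k(B \times W)^G$, so $B$ is $W$-rational.

Put $a := \dim M$. The first $a$ components of a generic point of $M^q$ are a basis of $M$, and the coordinates of the other components in this basis are invariant. Thus $M^q \sim M^a \times \A^{a(q-a)}$, where $a(q-a) \ge m$. Now apply Lemma \ref{cancel}(1).
\end{proof}

Repeated summands will come from the next lemma.

\begin{lem} \label{split}
Let $Z$ be a central subgroup scheme of $G$ and let $B$ be a generically free $G/Z$-variety. Let $\E$ be a vector bundle on $B$ and $M$ a representation, both for $G$, on which $Z$ acts by the same character. If $\dim M$ is at most the rank of $\E$, then $\E \cong \E' \oplus (B \times M)$ for some vector bundle $\E'$.
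\end{lem}

\begin{proof}
The bundle $\Hom(M, \E) \oplus \Hom(\E, M)$ is $G/Z$-equivariant. By Lemma \ref{noname} it has a section $(\phi, \psi)$ with $\psi\phi$ generically invertible. Take $\E' = \ker \psi$.
\end{proof}

\section{Tori and unipotent radicals} \label{red.sec}

In this section $\car k = 0$. The first lemma extends the monomial changes of variables used for diagonalizable groups in \cite{RY}.

\begin{lem} \label{torus}
There is an integer $q$, depending only on $G$ and $m$, such that every direct sum $X$ of $q$ nonzero vector bundles on a $W$-rational variety $B$ is $W$-ruled.
\end{lem}

\begin{proof}
The torus $T = \Gm^q$ acts on $X$ by scaling the summands. This action is generically free and commutes with $G$. Let $\Gamma$ be the kernel of the action of $T$ on $k(X)^G$. By Hilbert's Theorem 90, every character of $T/\Gamma$ is the weight of a nonzero eigenfunction in $k(X)^G$.

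For generic $x$ we have $\Gamma x \subseteq Gx$, because invariants separate generic orbits. So the stabilizer of $x$ in $G \times \Gamma$ maps onto $\Gamma$, and it maps injectively to $G$. Hence $\dim \Gamma \le \dim G$, and $\Gamma/\Gamma^\circ$ is a quotient of a finite subgroup of $G$ by \cite[Lemme 5.11]{BS}. By Jordan's theorem, the finite subgroups of $G$ are generated by boundedly many elements. Thus the character group of $\Gamma$ has a number of generators bounded in terms of $G$.

Let $q$ exceed this bound by $m$. By the theory of elementary divisors, the character group of $T$ has a basis $\chi_1, \ldots, \chi_q$ with $\chi_1, \ldots, \chi_m$ trivial on $\Gamma$. Choose $f_1, \ldots, f_m \in k(X)^G$ of these weights, and let $T_1 \cong \Gm^m$ be the common kernel of the other $\chi_i$. The open set where the $f_i$ are defined and nonzero is isomorphic to $Y \times T_1$, where $Y = \{ f_1 = \cdots = f_m = 1 \}$.

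It remains to see that $Y$ is $W$-rational. Applying Lemma \ref{noname} to each summand gives $X \times W \sim B \times W \times \A^r$, where $T$ acts only on $\A^r$ and does so diagonally. Hence $Y \times W \sim B \times W \times \A^r/T_1$, and $\A^r/T_1$ is rational.
\end{proof}

An affine bundle on $Y \times \A^m$ need not come from $Y$, because representations of non-reductive stabilizers have moduli. Nevertheless we have the following.

\begin{prop} \label{lift}
Let $X'$ be an affine bundle on a $W$-ruled variety $X$. If $X'$ is generically free, then $X'$ is $W$-ruled.
\end{prop}

\begin{proof}
For a point $x$ of a $G$-variety, write $R_x$ for the unipotent radical of $G_x$. Call a dominant $G$-map $Z \to X$ \emph{unipotent} if $R_x$ is transitive on the fiber over a generic $x$. In that case $G_x = R_x G_z$ for $z$ in the fiber. So the image of $R_z$ in $G_x/R_x$ is normal and unipotent, whence $R_z \subseteq R_x$. It follows that a composite of unipotent maps is unipotent. A unipotent map to a generically free variety is birational. So it suffices to prove, for every affine bundle $X' \to X$:
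\begin{equation} \label{lift.claim}
\parbox{4.1in}{If $X$ receives a unipotent map from a $W$-ruled variety, then so does $X'$.}
\end{equation}

\subsubsection*{Simple bundles}
Call a nonzero vector bundle \emph{simple} if it has no nonzero proper subbundle. If $\E$ is simple, then $R_x$ acts trivially on $\E_x$ for generic $x$, because the spaces $\E_x^{R_x}$ form a nonzero subbundle. If $\F$ is an affine bundle with linear part $\E$, then $R_x$ acts on $\F_x$ by translations, and these translations also form a subbundle of $\E$. Therefore $R_x$ acts on $\F_x$ either trivially or transitively.

\subsubsection*{Making stabilizers reductive}
We claim that every $W$-rational $Y$ receives a unipotent map from a $W$-rational variety whose generic points have reductive stabilizers.

Suppose $R_y \ne 1$ for generic $y \in Y$. Since $R_y$ acts nontrivially on $W$, the bundle $Y \times W$ is not a sum of simple ones. So it has a subbundle with no complement, and the fiberwise complements form an affine bundle with no section. Let $\F$ be an affine bundle on $Y$ with no section and of least rank. Its linear part is simple. Indeed, given a nonzero proper subbundle $\E'$, the bundle $\F/\E'$ would have a section, and so would the preimage of that section in $\F$.

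If $R_y$ acted trivially on $\F_y$, then the reductive group $G_y/R_y$ would have a fixed point there, contrary to Lemma \ref{noname}(2). So $\F \to Y$ is unipotent. The variety $\F$ is $W$-rational and its generic stabilizers have smaller dimension than those of $Y$. Repeating this proves the claim.

\subsubsection*{Proof of \eqref{lift.claim}}
If the linear part of $X'$ has a nonzero proper subbundle $\E'$, we factor $X' \to X'/\E' \to X$ and use induction on the rank. So assume that the linear part is simple. Let $Z = Y \times \A^m \to X$ be unipotent, with $Y$ being $W$-rational. By the claim we may assume that $G_y$ is reductive for generic $y$. By Lemma \ref{noname}(2), the affine bundle $\F := Z \times_X X'$ on $Z$ has a section, so it is a vector bundle.

Suppose $R_x$ is transitive on $X'_x$. Then the section defines a dominant map $Z \to X'$. Its fiber over $x' \in X'_x$ is an orbit of $R_x \cap G_{x'}$, which is contained in $R_{x'}$. So this map is unipotent.

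Suppose instead that $R_x$ acts trivially on $X'_x$. Then $R_x \subseteq R_{x'}$, so $\F \to X'$ is unipotent, and it suffices to show that $\F$ is $W$-ruled. Let $\F_0$ be the restriction of $\F$ to $Y \times \{t_0\}$ for a general $t_0 \in \A^m$. Representations of the reductive group $G_y$ do not deform, so $\F_{(y,t)} \cong \F_{(y,t_0)}$ as $G_y$-modules for generic $(y,t)$. Lemma \ref{noname}(2), applied to $\Hom(\F_0 \times \A^m, \F)$, gives $\F \cong \F_0 \times \A^m$. Finally, $\F_0$ is $W$-rational by Lemma \ref{cancel}(1).
\end{proof}

\section{Sums of Weyl dimensions} \label{sum.sec}

Fix a root system with $n \ge 1$ positive roots, and an integer $e \ge 1$. For a weight $\mu$, write $\mu_i$ for its coefficients with respect to the fundamental weights, and put $\mu^* := -w_0\mu$. Call $\mu$ \emph{full} if it is nonzero on every irreducible component of the root system. Put
\[
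D(\mu) := \prod_{\alpha > 0} \frac{\qform{\mu + \rho, \alpha^\vee}}{\qform{\rho, \alpha^\vee}}.
\]
This is a polynomial in the $\mu_i$ with nonnegative coefficients and constant term 1. For dominant $\mu, \mu'$ and $\gamma > 0$ we have:
\begin{equation} \label{weyl}
\text{if $\mu_i + 1 \ge \gamma(\mu'_i + 1)$ for all $i$, then $D(\mu) \ge \gamma^n D(\mu')$.}
\end{equation}

\begin{prop} \label{sum}
Let $\la$ be a full dominant weight whose largest coefficient $d$ is sufficiently large. There are dominant weights $\delta, \nu$ with $\la = \delta + \nu$, and a finite totally ordered set $\Sigma$ of dominant weights with first element $0$, such that the following hold, where $\hat\sigma := \delta + \sigma + \sigma^*$.
\begin{enumerate}
\item \label{sum.dom} $\nu - \sigma$ is dominant for all $\sigma \in \Sigma$. Every diagram automorphism fixing $\la$ fixes $\delta$ and each $\sigma \in \Sigma$.
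\item \label{sum.dist} The weights $\hat\sigma$ are distinct, and more than $3n$ of them are full.
\item \label{sum.eq} $\sum_{\sigma \in \Sigma} D(\hat\sigma) = eD(\nu) + 1$.
\item \label{sum.chain} $e\,(D(\nu) - D(\nu - \sigma)) < \sum_{\sigma' < \sigma} D(\hat\sigma')$ for every nonzero $\sigma \in \Sigma$.
\item \label{sum.gap} $D(\la) - D(\nu) \ge \log d$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We approximate the sum in \eqref{sum.eq} by taking consecutive multiples of one weight, and we correct the error with finite differences of $D$.

The constants implied by $\ll$, $\gg$, and $\asymp$ depend only on the root system and $e$, and $o(\cdot)$ refers to $d \to \infty$. Put $N := D(\la)$, so that $N > d$, and put $L := \lceil (\log d)^2 \rceil$. We also use an integer $\kappa \ge 2$, depending only on the root system, which is specified below.

\subsection*{The choice of $\delta$}
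For $\theta \in \{ 1, \frac12, \frac14, \ldots \}$, let $\delta(\theta)$ be the weight with coefficients $\kappa \lfloor \theta\la_i/\kappa \rfloor$. Then $\delta(\theta)_i + 1 \asymp \theta\la_i + 1$. By \eqref{weyl}, $D(\delta(\theta)) \gg \theta^n N$ and $D(\delta(\theta/2)) \gg D(\delta(\theta))$. Take the smallest $\theta$ with $D(\delta(\theta)) \ge NL/d$, and put $\delta := \delta(\theta)$ and $\nu := \la - \delta$. For large $d$,
\begin{equation} \label{delta}
NL/d \le D(\delta) \ll NL/d, \qquad \theta \le d^{-1/(2n)}, \qquad D(\nu) = N - o(N).
\end{equation}
Since $D$ has nonnegative coefficients, $N - D(\nu) \ge D(\delta) - 1 \ge L - 1$. This gives \eqref{sum.gap}.

Define three sums of distinct fundamental weights:
\begin{itemize}
\item $\omega$ is the sum of those whose coefficient in $\la$ equals $d$;
\item $\eta$ is the sum of those that occur in $\delta$ but not in $\omega + \omega^*$;
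\item $\tau$ is the sum of those that occur in $\la$ and belong to a component on which $\omega$ vanishes.
\end{itemize}
These weights and $\delta$ are fixed by every diagram automorphism fixing $\la$.

A \emph{point} $(x,y) \in \Z_{\ge 0}^2$ stands for the weight $\sigma = x\omega + y\eta$, and we put $f(x,y) := D(\hat\sigma)$. Thus $f$ is a constant times the product over $\alpha > 0$ of
\[
\qform{\delta + \rho, \alpha^\vee} + a_\alpha x + b_\alpha y, \quad \text{where } a_\alpha := \qform{\omega + \omega^*, \alpha^\vee}, \ b_\alpha := \qform{\eta + \eta^*, \alpha^\vee}.
\]
If $a_\alpha = b_\alpha = 0$, then $\qform{\delta, \alpha^\vee} = 0$, so $\alpha$ contributes the factor 1 to Weyl's formula. List the other positive roots as $\alpha_1, \ldots, \alpha_{\ell'}$, where $a_{\alpha_i} > 0$ exactly for $i \le \ell$. (If $\eta = 0$, then $\ell' = \ell$, and only points with $y = 0$ will be used.) Put
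\[
r_i := \qform{\delta + \rho, \alpha_i^\vee} + a_{\alpha_i} L,
\]
and number the roots so that $r_1 \le \cdots \le r_\ell$ and $r_{\ell+1} \le \cdots \le r_{\ell'}$. For all $i$,
\begin{equation} \label{r}
1 \le r_i \ll r_\ell \asymp \theta d + L \ll d^{1 - 1/(2n)}.
\end{equation}

\subsection*{Switches}
Let $0 \le s \le \ell'$ and $h \ge 1$ be integers. Put $z_i := (2^{i-1}h, 0)$ for $i \le \ell$ and $z_i := (0, 2^{i - \ell - 1})$ for $i > \ell$. A \emph{switch of type $(s,h)$} is a set of $2^s$ points of the form
\[
(x_0 + h, 0) + \sum\nolimits_{i \in I} z_i, \qquad I \subseteq \{ 1, \ldots, s \},
\]
where $x_0 \in [L, 2L]$ is a multiple of $\kappa$. The point indexed by $I$ has the sign $(-1)^{s - |I|}$. The \emph{value} of the switch is the signed sum of $f$ over its points.

\begin{lem} \label{value}
The value of a switch of type $(s,h)$ is positive and $\asymp w(s,h)$, where
\[
w(s,h) := h^{\min(s, \ell)} \prod_{s < i \le \ell} (r_i + h) \prod_{i > \max(s, \ell)} r_i.
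\]
\end{lem}

\begin{proof}
Put $s' := \min(s, \ell)$. By the mean value theorem, the value is the product of the lengths of $z_1, \ldots, z_s$ with $\partial_x^{s'} \partial_y^{s - s'} f$, evaluated at some real point with $x \asymp L + h$ and $0 \le y < 2^n$. At such a point, the factor of $f$ belonging to $\alpha_i$ is $\asymp r_i + h$ for $i \le \ell$ and $\asymp r_i$ for $i > \ell$. The derivative is a sum of positive terms, obtained by differentiating $s'$ of the first $\ell$ factors and $s - s'$ of the others. Up to a constant, the largest term is the one in which the smallest factors are differentiated.
\end{proof}

For type $(\ell', 1)$ the derivative is constant. So the value is a positive integer $c$ determined by the numbers $a_\alpha$ and $b_\alpha$. There are finitely many possibilities for $c$, independently of $\kappa$. We take $\kappa \ge 2$ to be a multiple of $c \prod_{\alpha > 0} \qform{\rho, \alpha^\vee}$ for all of them. Then weights that are congruent modulo $\kappa$ have values of $D$ that are congruent modulo $c$. Hence
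\begin{equation} \label{cong}
\parbox{4.1in}{switches of the same type have congruent values modulo $c$, and $f(x,0) \equiv 1 \pmod c$ whenever $\kappa \mid x$.}
\end{equation}

Put $Q(h) := \prod_{i \le \ell} (1 + h/r_i)$, and let $t \ge 1$ be the least power of 2 such that $tQ(t) \ge r_\ell$. Then $tQ(t) \asymp r_\ell$.

\begin{lem} \label{overlap}
$w(s,t) \gg w(s-1, 1)$ for $1 \le s \le \ell'$.
\end{lem}

\begin{proof}
We have $w(s-1,1) \asymp \prod_{i \ge s} r_i$. For $s \le \ell$, the ratio of the two sides is therefore
\[
\asymp \frac{t^s}{r_s} \prod_{s < i \le \ell} (1 + t/r_i).
\]
This is at least 1 if $r_s \le t$. Otherwise $\prod_{i \le s} (1 + t/r_i) \ll t^{s-1}$, so the ratio is $\gg tQ(t)/r_s \ge 1$.

For $s > \ell$, the ratio is $\asymp t^\ell/r_s$. As $t \ll r_\ell$, we have $Q(t) \ll t^{\ell - 1}$. So $t^\ell \gg r_\ell \gg r_s$.
\end{proof}

Let $h_0$ be the largest power of 2 not exceeding $d/L$, and consider the list of types
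\begin{equation} \label{list}
(0, h_0), (0, h_0/2), \ldots, (0,1),\ (1,t), (1,t/2), \ldots, (1,1),\ (2,t), \ldots, (\ell', 1).
\end{equation}
It has $\ll \log d$ entries. By Lemma \ref{overlap}, the number $w$ attached to each entry is $\ll$ the number attached to the next one.

Let $A$ be a constant, chosen below. Select $A$ switches of each type in the list, all pairwise disjoint. This is possible for large $d$: there are $\gg (\log d)^2$ choices for $x_0$, and each point already used excludes at most $2^n$ of them. Let $P$ be the union of the selected switches. Then $|P| = o(L)$, and all points of $P$ satisfy $L < x = o(d)$ and $y < 2^n$. At a point of a switch with $s \ge 1$, \eqref{delta} and \eqref{r} give
\begin{equation} \label{small}
f(x,y) \ll Q(t) \prod\nolimits_i r_i \ll r_\ell L^n D(\delta) \ll N L^{n+1} d^{-1/(2n)}.
\end{equation}

\subsection*{Construction of $\Sigma$}
We build $\Sigma$ in four steps. At each stage, the \emph{deficit} is $eD(\nu) + 1 - \sum_{\sigma \in \Sigma} D(\hat\sigma)$.

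\subsubsection*{Step 1}
Start with the negative points of all selected switches. (A switch with $s = 0$ has none.) If $\tau \ne 0$, add the weights $x\omega + \tau$ for $1 \le x \le 3n+1$, each of which has $D(\hat\sigma) \ll D(\delta)$. By \eqref{delta} and \eqref{small}, the sum so far is $o(N)$.

\subsubsection*{Step 2}
Add the points $(x,0) \notin P$ for $x = 0, 1, 2, \ldots$, stopping just before the first one, $(x_1, 0)$, that would make the deficit negative. Since $f \ge NL/d$, we have $x_1 \ll d/L$. Since $\sum_{x \le L} f(x,0) \ll L^{n+1} D(\delta) = o(N)$, we have $x_1 > L$. At least $x_1/4$ of the added points have $x \ge x_1/2$, and for these $f(x,0) \ge 2^{-n} f(x_1, 0)$. Therefore $f(x_1, 0) \ll N/x_1 = o(N)$.

\subsubsection*{Step 3}
Using \eqref{cong}, remove some of the points $(\kappa, 0), (2\kappa, 0), \ldots, ((c-1)\kappa, 0)$ so that the deficit becomes divisible by $c$. Call the points that remain from Step 2 \emph{plain}. The deficit is now less than $c f(x_1, 0)$, which is both $o(N)$ and $\ll w(0, h_0)$. In particular,
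\begin{equation} \label{plain}
\text{the sum of $f$ over the plain points is $eD(\nu) - o(N)$.}
\end{equation}

\subsubsection*{Step 4}
To \emph{flip} a switch is to replace its negative points in $\Sigma$ by its positive points. This lowers the deficit by the value of the switch. Go through the list \eqref{list} in order. For each type but the last, flip switches $c$ at a time for as long as the deficit stays nonnegative. By \eqref{cong}, the deficit remains divisible by $c$.

Inductively, the deficit on reaching a type $(s,h)$ is $\ll w(s,h)$, so a bounded number of switches of that type are flipped. On leaving the type, the deficit is less than the total value of $c$ such switches. So it is $\ll w(s,h)$, and hence $\ll$ the number $w$ attached to the next type. These bounds do not involve $A$, and we take $A$ large enough that the supply of switches never runs out. At the last type the deficit is a bounded multiple of $c$ and each switch has value $c$, so flipping them one at a time brings the deficit to zero. This gives \eqref{sum.eq}.

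\subsection*{Verification of the other properties}
Each $\sigma \in \Sigma$ is $x\omega + y\eta$ or $x\omega + \tau$, with $x = o(d)$ and $y < 2^n$. We have $\nu_i \ge (1 - \theta)\la_i$ for all $i$. Moreover, $\la_i \ge 1/\theta$ for the fundamental weights in $\eta$, and $\la_i \ge 1$ for those in $\tau$. It follows that $\nu - \sigma$ is dominant, which gives \eqref{sum.dom}. It also follows that $(\nu - \sigma)_i + 1 \ge (\la_i + 1)/4$, so
\begin{equation} \label{rank}
D(\nu - \sigma) \ge 4^{-n} N.
\end{equation}

No fundamental weight in $\omega + \omega^*$ occurs in $\eta + \eta^*$ or $\tau + \tau^*$. So $\hat\sigma$ determines $x$, and distinct points give distinct $\hat\sigma$. A point with $x \le 3n+1$ has $y = 0$, so there is no coincidence with the weights $x\omega + \tau$ either. If $\tau \ne 0$, those $3n+1$ weights have $\hat\sigma$ full. If $\tau = 0$, then $\omega$ is full, and so is $\hat\sigma$ for each plain point with $x > 0$. This gives \eqref{sum.dist}.

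Order $\Sigma$ by listing the plain points first, by increasing $x$, and then the other elements in any order. A plain point $(x,0)$ with $x \ge 1$ is preceded by at least $x/4$ plain points, because $\kappa \ge 2$, $|P| = o(L)$, and $P$ has no points with first coordinate $\le L$. So the right side of \eqref{sum.chain} is at least $xNL/(4d)$. By \eqref{weyl}, $D(\nu - x\omega) \ge (1 - 2x/d)^n D(\nu)$, so the left side is at most $2enxN/d$, which is smaller. For the elements that are not plain, \eqref{sum.chain} follows from \eqref{plain} and \eqref{rank}. This completes the proof of Proposition \ref{sum}. \qed

\section{A linear fibration of $V(\la)$} \label{fib.sec}

In this section $\car k = 0$, and $V(\mu)$ denotes the irreducible module with highest weight $\mu$ for a simply connected semisimple group $\widetilde{H}$. Let $\la$ be full, let $H$ be the image of $\widetilde{H}$ in $\GL(V(\la))$, and let $\Hh$ be the normalizer of $H$ there.

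Let $\Theta$ be the group of pinned automorphisms of $\widetilde{H}$ that fix $\la$. It acts on each $V(\mu)$ with $\mu$ fixed by $\Theta$, fixing the highest weight vectors. By Schur's lemma, $\Hh = (H \cdot \Gm) \rtimes \Theta$, and $\Hh/\Gm$ acts faithfully on $H$ by conjugation.

\begin{prop} \label{fib}
Fix $\widetilde{H}$ and a vector space $E$ of dimension $e \ge 1$. Suppose that the largest coefficient $d$ of $\la$ is sufficiently large. Then there are a projective space $B$, on which $\Hh/\Gm$ acts generically freely, and an $\Hh$-stable subbundle $\E \subseteq B \times V(\la)$ of rank at least $\log d$, such that the projection $\E \ot E \to V(\la) \ot E$ is birational.
\end{prop}

\begin{proof}
The Cartan product $V(\mu') \ot V(\mu) \to V(\mu + \mu')$ is multiplication of sections of line bundles on the flag variety, so it has no zero divisors. Thus a highest weight vector of $V(\mu')$ defines an injection $V(\mu) \to V(\mu + \mu')$. By duality, a highest weight vector of $V({\mu'}^*)$ defines a surjection $V(\mu + \mu') \to V(\mu)$.

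Take $\delta$, $\nu$, and $\Sigma$ from Proposition \ref{sum}. For $\sigma \in \Sigma$, compose two such maps to get
\[
u_\sigma \colon V(\la) \twoheadrightarrow V(\nu - \sigma) \hookrightarrow V(\nu).
\]
The cokernel of $u_\sigma$ has dimension $c_\sigma := D(\nu) - D(\nu - \sigma)$. As an element of $\Hom(V(\la), V(\nu))$, the map $u_\sigma$ is a $\Theta$-fixed highest weight vector of weight $(\delta + \sigma)^* + \sigma = \hat\sigma^*$. So it generates a $\Theta$-stable irreducible submodule $U_\sigma$ of dimension $D(\hat\sigma)$. These submodules are pairwise non-isomorphic. Put
\[
U := \bigoplus\nolimits_{\sigma \in \Sigma} U_\sigma \quad \text{and} \quad B := \PP(U),
\]
so that $\dim B = eD(\nu)$. The group $\Hh/\Gm$ acts on $B$. Over the open set of surjective maps, which contains $u_0$, the kernels form a bundle $\E$ of rank $g := D(\la) - D(\nu) \ge \log d$.

\subsubsection*{Degeneracy loci}
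For $c \ge 1$, let $B_c \subset B$ be the closed set of maps whose cokernel has dimension at least $c$. We claim that $B_c$ is empty or has codimension greater than $ec$.

The only points of $B$ fixed by the Borel subgroup are the $[u_\sigma]$. By Borel's fixed point theorem, every nonempty closed $H$-stable subset of $B$ contains one of them. So if $B_c$ is nonempty, there is a first $\sigma$ with $c_\sigma \ge c$, and $\sigma \ne 0$. For the same reason, $B_c$ does not meet $\PP(\bigoplus_{\sigma' < \sigma} U_{\sigma'})$. By the projective dimension theorem and Proposition \ref{sum}\eqref{sum.chain},
\[
\operatorname{codim} B_c \ge \sum\nolimits_{\sigma' < \sigma} D(\hat\sigma') > e c_\sigma \ge ec.
\]

\subsubsection*{Birationality}
Consider
\[
I := \{ ([u], v) \in B \times (V(\la) \ot E) \mid (u \ot 1)v = 0 \}.
\]
The fibers of $I \to V(\la) \ot E$ are linear subspaces of $B$. They are nonempty because $\dim U > \dim (V(\nu) \ot E)$. By the claim, the part of $I$ over $B_c \setminus B_{c+1}$ has dimension less than
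\[
(eD(\nu) - ec) + e(g + c) = eD(\la).
\]
So the fiber over a generic $v$ lies in the part of $I$ over $B \setminus B_1$. That part is $\E \ot E$, which is irreducible of dimension $eD(\la)$. Hence the generic fiber is finite, and being linear it is one point.

\subsubsection*{Generic freeness}
If $\hat\sigma$ is full, then $\Hh/\Gm$ acts faithfully on $\PP(U_\sigma)$. There are more than $3n \ge \dim H$ such $\sigma$, and $B$ dominates the product of the corresponding $\PP(U_\sigma)$. Choose generic points in these factors one after another. The dimension of the common stabilizer drops at each step until it is zero, and one further step makes the stabilizer trivial.
\end{proof}

\begin{prop} \label{irred}
Let $G$ be a linear algebraic group in characteristic zero. Every irreducible representation $V$ of $G$ of sufficiently large dimension is $W$-ruled.
\end{prop}

\begin{proof}
Here ``bounded'' means bounded in terms of $G$. By Clifford theory, $V$ is induced from a representation $V_1 \ot E$ of a subgroup $G' \supseteq G^\circ$, where $G^\circ$ acts irreducibly on $V_1$ and trivially on $E$, and $[G : G'] \dim E \le [G : G^\circ]$.

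The image of $G^\circ$ in $\GL(V_1)$ is reductive. Its derived group $H$ has one of finitely many root systems, and $V_1 = V(\la)$ for a full weight $\la$ whose largest coefficient tends to infinity with $\dim V$. Every element of $G'$ normalizes $H \ot 1$ and its linear span $\End(V_1) \ot 1$. So $G'$ acts through $(\Hh \times \GL(E))/\Gm$.

Up to isomorphism, the pair $\Gm \subset \Hh$ is determined by the root system, the central character of $\la$, and $\Theta$. So there are finitely many possibilities for it, and $\Hh$ has a representation $M_0 \ne 0$ of bounded dimension on which $\Gm$ acts by scalar multiplication.

Fix $q$. For $\dim V$ large, apply Proposition \ref{fib}, and then apply Lemma \ref{split} to the group $\Hh$ and the module $M_0^q$. This gives a $G'$-equivariant birational isomorphism between $V_1 \ot E$ and $(\E' \ot E) \times (M_0 \ot E)^q$, where $\E'$ is a vector bundle on a projective space.

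Now apply the functor that sends a $G'$-variety $X$ to the $G$-variety of $G'$-maps $G \to X$. This variety is a product of $[G:G']$ copies of $X$, and for a representation it is the induced representation. We obtain $V \sim \E'' \times M^q$, where $\E''$ is a vector bundle on a product of projective spaces and $M \ne 0$ has bounded dimension. Taking $q$ large enough, Lemma \ref{repeat} applies.
\end{proof}

\section{Proof of Theorem \ref{MT.p}} \label{p.sec}

In prime characteristic, Steinberg's tensor product theorem supplies the fibration. Let $Z$ be the scheme-theoretic center of $G$ and put $\bar{G} := G/Z$. As $V$ is faithful and irreducible, $Z$ acts on it by a faithful character and $\bar{G}$ embeds in $\PGL(V)$. There are only finitely many faithful characters of $Z$. So we may fix that character, and a representation $M \ne 0$ of $G$ on which $Z$ acts by it. Put $q := \dim M + m$.

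By \cite{St}, we have $V = V_0 \ot V_1 \ot \cdots \ot V_r$ as a module for the simply connected cover of $\bar{G}$, where $V_i$ is the $i$-th Frobenius twist of a restricted irreducible module. The dimensions of the $V_i$ are bounded in terms of $G$ and $p$. For $i \ge 1$, the map $\bar{G} \to \PGL(V_i)$ factors through the Frobenius map and so has zero differential. Hence $\bar{G} \to \PGL(V_0)$ is injective on Lie algebras. Its kernel is then \'etale and normal, so central, so trivial.

If $\dim V$ is large, we can group the factors as $V = V_0 \ot V' \ot V''$ in such a way that $b := \dim V''$ satisfies
\[
b^2 \ge q \dim M \quad \text{and} \quad \dim V' \ge b + \dim G.
\]
Let $B$ be the Grassmannian of $b$-dimensional subspaces of $V_0 \ot V'$, with tautological bundle $\mathcal{S}$. A generic vector of $V$ is an injective map $(V'')^* \to V_0 \ot V'$. So $V \sim \mathcal{S} \ot V''$, a vector bundle of rank $b^2$ on $B$.

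We check that $\bar{G}$ acts generically freely on $B$. A nontrivial element of $\bar{G}(k)$ or of $\Lie(\bar{G})$ is represented on $V_0 \ot V'$ by an operator $\phi \ot \psi$ with $\phi$ not scalar and $\psi$ invertible. (For the Lie algebra, $\psi = 1$.) Putting $\psi$ in triangular form shows that each eigenspace of this operator has codimension at least $\dim V'$. A nonzero subspace stable under the operator meets some eigenspace nontrivially. So the stable subspaces form a subset of $B$ of codimension at least
\[
\dim V' - b + 1 > \dim \bar{G}.
\]
Hence a generic point of $B$ has trivial stabilizer in both $\bar{G}(k)$ and $\Lie(\bar{G})$.

Since $Z$ acts freely on $V \setminus \{0\}$, it follows that $V$ is generically free. Lemma \ref{split} gives $V \sim \E' \times M^q$, so $V$ is $W$-ruled by Lemma \ref{repeat}. Lemma \ref{cancel}(2) finishes the proof. \qed

\section{Proof of Theorem \ref{MT}} \label{MT.sec}

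It suffices to find a quotient module of $V$ that is $W$-ruled. Indeed, $V$ is an affine bundle on any such quotient, so it is $W$-ruled by Proposition \ref{lift}, and Lemma \ref{cancel}(2) applies. Take $q$ as in Lemma \ref{torus} and put $l := q(\dim G + 1)$.

\subsubsection*{Case $V$ has length at least $l$}
Choose a composition series $V = V_0 \supset V_1 \supset \cdots$ and put $X_i := V/V_i$. The dimension of the stabilizer of a generic point of $X_i$ is non-increasing in $i$. So it takes the same value at $a$ and $a + q$, for some $a$.

For generic $x \in X_a$, the group $G_x^\circ$ then fixes a generic point of the fiber of $X_{a+q} \to X_a$ over $x$. Thus $G_x$ acts on this fiber through a finite group. By Lemma \ref{noname}(2), the affine bundle $X_{a+q} \to X_a$ has a section, and the filtration of its linear part $X_a \times V_a/V_{a+q}$ splits. So $X_{a+q}$ is birationally a direct sum of $q$ nonzero vector bundles on the $W$-rational variety $X_a$. It is $W$-ruled by Lemma \ref{torus}.

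\subsubsection*{Case $V$ has length less than $l$}
Let $\mathfrak{u}$ be the Lie algebra of the unipotent radical of $G$. Then $\mathfrak{u}^l V = 0$, so
\[
\dim V \le (1 + \dim \mathfrak{u})^l \dim (V/\mathfrak{u}V).
\]
The module $V/\mathfrak{u}V$ is a direct sum of fewer than $l$ irreducible modules. So if $\dim V$ is large, then $V$ has an irreducible quotient of large dimension. That quotient is $W$-ruled by Proposition \ref{irred}. \qed

\section{Proof of Corollary \ref{MT.hyp}} \label{hyp.sec}

Put $l := n + 1$. The moduli space is birational to $V/G$, where $V$ is the space of forms of degree $d$ in $l$ variables and $G = \GL_l/\mu_d$. For large $d$, the representation $V$ is generically free, for example by Proposition \ref{fib}. The group $G$ is the quotient of $\SL_l \times \Gm$ by $\{ (\zeta, \zeta^{-d}) \mid \zeta \in \mu_l \}$, so it depends only on $d$ modulo $l$. By Corollary \ref{MT.rat}, it suffices to prove that $V/G$ is stably rational.

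Call two groups \emph{equivalent} if their generically free representations have stably birational quotients. By Hilbert's Theorem 90, a group is equivalent to any normal subgroup with quotient $\Gm$. So $G$, $\SL_l/\mu_r$, and $\GL_l/\mu_r$ are equivalent, and $\GL_r/\mu_r$ is equivalent to $\PGL_r$.

Suppose $l = rs$ with $r$ and $s$ coprime. Let $W$ and $W'$ be generically free representations of $\GL_l/\mu_r$ and $\GL_r/\mu_r$. Put $\Gamma := (\GL_l \times \GL_r)/\mu_r$, with $\mu_r$ embedded diagonally, and $M := \Hom(k^r, k^l)$. Both $W' \oplus M^s$ and $W \oplus M$ are generically free for $\Gamma$.

As $\GL_l$ has a dense free orbit in $M^s$, the quotient of $W' \oplus M^s$ is $W'/(\GL_r/\mu_r)$. The quotient of $W \oplus M$ is $(W \times \Gr(r,l))/(\GL_l/\mu_r)$. Over the field of invariants of $W$, this is a generalized Severi--Brauer variety of an algebra of degree $l$ and exponent dividing $r$. The index of that algebra divides $r$, because $r$ and $s$ are coprime. So the variety has a rational point and is rational.

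Therefore $G$ is equivalent to $\PGL_r$. The generically free representations of $\PGL_r$ have stably rational quotients when $r \mid 420$; see \cite{BL} and \cite[\S1.2.1]{Boh}. This proves (2).

For $n \le 6$, the only case not covered by (2) is $l = 4$, $r = 2$. Here $\SL_4/\mu_2 \cong \SO_6$. The sum of five copies of the natural module of $\SO_6$ is generically free, and the entries of the Gram matrix freely generate its field of invariants. This proves (1). \qed

\begin{thebibliography}{BBvB12}

\bibitem[BF03]{BF}
G.~Berhuy and G.~Favi, \emph{Essential dimension: a functorial point of view (after A.~Merkurjev)}, Doc. Math. \textbf{8} (2003), 279--330.

\bibitem[BL91]{BL}
C.~Bessenrodt and L.~Le~Bruyn, \emph{Stable rationality of certain $\PGL_n$-quotients}, Invent. Math. \textbf{104} (1991), 179--199.

\bibitem[BBvB11]{BBB1}
F.~Bogomolov, C.~B\"ohning, and H.-C. Graf~von Bothmer, \emph{Rationality of quotients by linear actions of affine groups}, Sci. China Math. \textbf{54} (2011), 1521--1532.

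\bibitem[BBvB12]{BBB2}
F.~Bogomolov, C.~B\"ohning, and H.-C. Graf~von Bothmer, \emph{Linear bounds for levels of stable rationality}, Cent. Eur. J. Math. \textbf{10} (2012), 466--520.

\bibitem[BK86]{BK}
F.A. Bogomolov and P.I. Katsylo, \emph{Rationality of some quotient varieties}, Math. USSR-Sb. \textbf{54} (1986), 571--576.

\bibitem[B\"oh09]{Boh}
C.~B\"ohning, \emph{The rationality problem in invariant theory}, arXiv:0904.0899.

\bibitem[BvB10]{BB}
C.~B\"ohning and H.-C. Graf~von Bothmer, \emph{Rationality of the moduli spaces of plane curves of sufficiently large degree}, Invent. Math. \textbf{179} (2010), 159--173.

\bibitem[BvBK09]{BBK}
C.~B\"ohning, H.-C. Graf~von Bothmer, and J.~Kr\"oker, \emph{Rationality of moduli spaces of plane curves of small degree}, arXiv:0904.0890.

\bibitem[Bor91]{Borel}
A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[BS64]{BS}
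A.~Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964), 111--164.

\bibitem[GG20]{GG}
S.~Garibaldi and R.M. Guralnick, \emph{Generically free representations III: extremely bad characteristic}, Transform. Groups \textbf{25} (2020), 819--841.

\bibitem[Kat89]{Kat89}
P.I. Katsylo, \emph{Rationality of moduli varieties of plane curves of degree $3k$}, Math. USSR-Sb. \textbf{64} (1989), 375--381.

\bibitem[Kat92]{Kat92}
P.I. Katsylo, \emph{On the birational classification of linear representations}, preprint, Max-Planck-Institut f\"ur Mathematik, 1992.

\bibitem[Ma13]{Ma}
S.~Ma, \emph{Rationality of fields of invariants for some representations of $\SL_2 \times \SL_2$}, Compos. Math. \textbf{149} (2013), 1225--1234.

\bibitem[Pop07]{Popov}
V.L. Popov, \emph{Birationally nonequivalent linear actions; Cayley degrees of simple algebraic groups; and singularities of two-dimensional quotients}, Oberwolfach problem session, arXiv:math/0702533.

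\bibitem[PV92]{PV}
V.L. Popov and E.B. Vinberg, \emph{Some open problems in invariant theory}, Contemp. Math. \textbf{131} (1992), Part 3, 485--497.

\bibitem[RY02]{RY}
Z.~Reichstein and B.~Youssin, \emph{A birational invariant for algebraic group actions}, Pacific J. Math. \textbf{204} (2002), 223--246.

\bibitem[Ros56]{Ros}
M.~Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem[SB88]{SB}
N.I. Shepherd-Barron, \emph{The rationality of some moduli spaces of plane curves}, Compositio Math. \textbf{67} (1988), 51--88.

\bibitem[Ste63]{St}
R.~Steinberg, \emph{Representations of algebraic groups}, Nagoya Math. J. \textbf{22} (1963), 33--56.

\end{thebibliography}

\end{document}
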